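# The giant component of random real algebraic submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a real projective manifold of dimension $n$, with a positive real line bundle $L$ and a real vector bundle $E$ of rank $k$. We study the real zero set of a Gaussian random section of $E\otimes L^d$ when its dimension $n-k$ is at least two. With high probability it has exactly one large connected component in each component of $\mathbb RX$, and all its other components have diameter $O(\log d/\sqrt d)$. The large component surjects onto the ambient fundamental group and carries a universal positive fraction of the volume. It also carries a positive proportion of every intermediate expected Betti number. These results rest on exponential local uniqueness for the zero set of the Bargmann–Fock field $\mathbb R^n\to\mathbb R^k$, which we prove in every codimension.

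## 1 Introduction

Fix a smooth complex projective variety $X$ of dimension $n$ with an antiholomorphic involution, whose real locus $\mathbb RX$ is not empty. Let $(L,h_L)$ and $(E,h_E)$ be real holomorphic Hermitian bundles on $X$, of ranks $1$ and $k\ge1$, the first being positively curved. Distances, diameters and volumes refer to the ambient Kähler metric $g_{h_L}$, with Kähler form $c_1(L,h_L)$.

A smooth volume measure invariant under the involution makes the space $\mathbb RH^0(X,E\otimes L^d)$ of real holomorphic sections Euclidean. Let $\sigma$ be a standard Gaussian vector of this space. For large $d$, its real zero set $\mathbb RC_\sigma$ is almost surely a smooth manifold of dimension $n-k$. The basic example is the common zero set in $\mathbb RP^n$ of $k$ independent Kostlan polynomials.

Gayet and Welschinger [GW] asked for the typical topology of $\mathbb RC_\sigma$ and proved that its expected Betti numbers have order $\sqrt d^{\,n}$. Their lower bound comes from components of diameter $O(1/\sqrt d)$. Are there large components as well, how many, and how much of the topology do they carry? We answer these questions under the assumption, made throughout the paper, that
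$$n-k\ge2 .$$

### 1.1 The giant component

**Theorem 1.1.1.** *Let $Y$ be a connected component of $\mathbb RX$. There are $c,C>0$ such that, for $d$ large and $C\log d\le r\le c\sqrt d$, the following holds with probability at least $1-e^{-cr}$. The manifold $\mathbb RC_\sigma\cap Y$ has a connected component $G_\sigma$ such that:*

1. *every point of $Y$ is within distance $2r/\sqrt d$ of $G_\sigma$;*
2. *every other component has diameter less than $r/\sqrt d$;*
3. *any two points of $G_\sigma$ at distance at most $6r/\sqrt d$ are joined in $G_\sigma$ by a path of diameter at most $22r/\sqrt d$.*

This gives a real counterpart of the Lefschetz theorem for fundamental groups.

**Corollary 1.1.2.** *On the event of Theorem 1.1.1, the map $\pi_1(G_\sigma)\to\pi_1(Y)$ is onto. Its kernel is normally generated by loops of diameter at most $100r/\sqrt d$.*

### 1.2 Volume and topology of the giant component

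Define $G_\sigma$ by Theorem 1.1.1 with $r=\log^2d$, and set $G_\sigma=\emptyset$ on the exceptional event. For a closed connected manifold $\Sigma$ of dimension $n-k$, let $N_\Sigma(G_\sigma)$ be the largest number of disjoint copies in $G_\sigma$ of $\Sigma$ minus an open disc. These copies are connected summands of $G_\sigma$.

**Theorem 1.2.1.**

1. *The ratio $\mathrm{Vol}(G_\sigma)/\mathrm{Vol}(\mathbb RC_\sigma\cap Y)$ converges in probability to a constant $\theta_{n,k}\in(0,1)$ which depends only on $n$ and $k$.*
2. *For every closed connected submanifold $\Sigma\subset\mathbb R^n$ of codimension $k$ with trivial normal bundle, there is $c'_\Sigma>0$, independent of $X,L,E$, such that*
$$\liminf_{d\to\infty}\frac1{\sqrt d^{\,n}}\,\mathbb E\big(N_\Sigma(G_\sigma)\big)\ge c'_\Sigma\,\mathrm{Vol}(Y).$$

Take $\Sigma=S^i\times S^{n-k-i}$ with $0<i<n-k$. Together with the upper bound of [GW], the theorem shows that the single component $G_\sigma$ accounts for a positive proportion of $\mathbb E(b_i(\mathbb RC_\sigma))$.

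### 1.3 The local model

At scale $1/\sqrt d$, the section $\sigma$ converges to the *Bargmann–Fock field* $f:\mathbb R^n\to\mathbb R^k$. Its coordinates are independent centred Gaussian fields with covariance $e^{-\pi|x-y|^2/2}$.

**Theorem 1.3.1.** *Almost surely, $f^{-1}(0)$ has exactly one unbounded connected component. The probability that a bounded component of diameter at least $r$ meets the unit ball is at most $Ce^{-cr}$.*

### 1.4 Some related results

The number of components obeys the law of large numbers of Nazarov and Sodin [NS]. Wigman [Wi] treated the Betti numbers of components contained in balls, and discussed whether giant components contribute at the same order.

For $k=1$ and $n\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville [DRRV] proved that $f^{-1}(0)$ has an unbounded component, and Severo [Se] proved that it is unique. These proofs use the excursion sets $\{f\ge0\}$, which have no analogue when $k\ge2$. Moreover, uniqueness in infinite volume does not by itself transfer to a compact manifold. For that one needs local uniqueness, which is stated as an expectation for excursion sets in [DRRV]. Muirhead and Wigman [MW] obtained a statement like Theorem 1.1.1 for supercritical excursion sets on the two-sphere.

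The assumption $n-k\ge2$ cannot simply be dropped: for $n=2$ and $k=1$, all components of $f^{-1}(0)$ are bounded [Al, BG]. We do not settle the case of curves in dimension $n\ge3$, which includes the vortex lines of [NC].

The proof has three steps.

* We show that $f^{-1}(0)$ realizes all the connections of a finite-range model to which independent solid cubes are added. This uses surgery along arcs, and the fact that the noise in a single unit cube can approximate any surgery.
* We show that this model has a dense connected skeleton. Long paths come from antiperiodic boundary conditions. These leave the local law unchanged, but force long paths for topological reasons. Sheffield and Yadin [SY] used a different topological argument to exclude exponential decay in tricolor percolation. We then use decision trees as in [DRT], a reflection as in [Ce], and the merging scheme of Benjamini and Tassion [BT], see also [DGRS].
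* We show, by a counting argument, that every long path of $f^{-1}(0)$ is attached to the skeleton. Cameron–Martin shifts whose topological effect is local already appear in [Se].

No correlation inequality is used. Section 2 carries out these steps. Section 3 derives exponential estimates, transfers them to $X$ and proves the results stated above.

## 2 Percolation of the Bargmann–Fock zero set

### 2.1 Statement of the results

Write $f=\varphi*W$, where $\varphi(x)=2^{n/4}e^{-\pi|x|^2}$ and $W$ is an $\mathbb R^k$-valued white noise. We denote by $Z(g)$ the zero set of a map $g$ and by $B(x,r)$ the closed Euclidean ball. We set
$$\Lambda_r(x)=x+[-r,r]^n,\qquad \Lambda_r=\Lambda_r(0),\qquad Q_z=\Lambda_{1/2}(z)\quad(z\in\mathbb Z^n).$$
The positive constants $c,C$ may change from line to line. This section proves the following.

**Theorem 2.1.1.** *With probability tending to one as $R\to\infty$:*

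*(a) $Z(f)$ contains a path from $B(0,\sqrt R)$ to $\partial B(0,R)$;*

*(b) any two paths of diameter at least $\sqrt R$ in $Z(f)\cap B(0,R)$ are joined in $Z(f)\cap B(0,3R)$.*

We use the standard facts on Gaussian measures found in [Bo]. Among them is the concentration inequality: if a seminorm $N$ satisfies $N(h)\le\lambda\|h\|_{L^2}$, then $\mathbb P(N(W)\ge\mathbb EN(W)+t)\le e^{-t^2/2\lambda^2}$.

### 2.2 Transversality and surgery

For a map $g$ with values in $\mathbb R^k$, let $|g|_j(x)$ be the sum of the norms at $x$ of its derivatives of order at most $j$. We measure transversality by
$$\tau_g(x)=|g(x)|+\min_{|w|=1}|(D_xg)^*w|,\qquad Z_\ell(g)=Z(g)\cap\{\tau_g\ge\ell\}.$$
A zero is *regular* if $\tau_g>0$ there. Note that $|\tau_g-\tau_{g'}|\le|g-g'|_1$. The implicit function theorem gives, for all $M,\ell>0$, a radius $\epsilon>0$ with the following property.

$(*)$ If $x\in Z_\ell(g)$ and $|g|_2\le M$ on $B(x,1)$, then every zero in $B(x,\epsilon)$ is joined to $x$ in $Z_{\ell/2}(g)\cap B(x,1)$.

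**Lemma 2.2.1.** *Let $g,e$ be $C^2$ maps, $K\subset Z(g)$ and $0<\epsilon\le1/2$. Assume that $\tau_g>0$ and $|e|_1\le\epsilon\tau_g$ on the closed $2\epsilon$-neighbourhood of $K$. Then a canonical isotopy, moving points by at most $2\epsilon$, carries $K$ into $Z(g+e)$. If the assumption holds on $\mathbb R^n$, it gives a diffeomorphism $Z(g)\to Z(g+e)$.*

*Proof.* Follow the flow $\dot x=-A^*(AA^*)^{-1}e(x)$ for $t\in[0,1]$, where $A=D_x(g+te)$. It preserves the equation $g+te=0$. Its speed is at most $|e|/\tau_{g+te}\le2\epsilon$, and it can be run backwards. ∎

The next lemma connects all the sheets of a zero set which enter a ball.

**Lemma 2.2.2.** *Let $B$ be an open ball centred at $0$, and let $M,\ell>0$. There are $\ell'\in(0,\ell)$ and a finite set $\mathcal U$ of smooth maps with the following property. For every $g$ with $|g|_2\le M$ on $3B$, there are:*

* *an open ball $B'$ with $\overline B\subset B'\subset2B$,*
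* *a map $u\in\mathcal U$ with compact support in $B'$,*
* *a compact path-connected set $T\subset Z_{\ell'}(g+u)\cap3B$,*

*such that $T$ contains $Z_\ell(g)\cap\partial B'$ and meets every ball $z+B$, $z\in\mathbb Z^n$, which meets $B'$. If $\tau_g\ge\ell$ on $3B$, then moreover $\tau_{g+u}\ge\ell'$ on $3B$.*

*Proof.* The closure of this family of maps in $C^1(\overline{3B})$ is compact. It is therefore enough to treat a neighbourhood of each $g$ in the closure, with fixed $B'$, $u$ and $\ell'$.

Let $S$ be the manifold of regular zeros of $g$. Since $Dg$ is Lipschitz, the spheres tangent to $S$ are parametrized in a locally Lipschitz way by its $n$-dimensional normal bundle. They form a null set in the $(n+1)$-dimensional space of spheres, so we may choose $\partial B'$ transverse to $S$. The compact set $K=Z_\ell(g)\cap\partial B'$ meets finitely many components $S_1,\dots,S_N$ of $S\cap\partial B'$, and these have positive dimension.

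As $n\ge3$, there are disjoint embedded $C^1$ arcs from $S_i$ to $S_{i+1}$, for $i$ modulo $N$, with interiors in $B'$ and with initial and final segments in $S$. We let the first arc visit all the required balls $z+B$. If $N=0$, we take a single arc in $B'$ visiting them, with no end segments.

Near one of these arcs, choose coordinates $(t,v)\in\mathbb R\times\mathbb R^{n-1}$ in which the arc is $v=0$. On the end segments, $\partial_vg(t,0)$ is onto. Since $n-1>k$, the space of surjections $\mathbb R^{n-1}\to\mathbb R^k$ is connected. So there is a smooth family of surjections $A_t$ which is close to $\partial_vg(t,0)$ on the end segments. Replace $g$ by
$$(1-\chi)\,g+\chi\,A_tv .$$
Here $\chi$ is a cut-off function supported in $B'$, very close to the arc, and equal to $1$ near the part of the arc outside the end segments. The whole arc now consists of regular zeros.

Doing this for all arcs gives a $C^1$ map $g'$, equal to $g$ outside a compact subset of $B'$. One component of its regular zero set contains $K$ and meets the required balls. In this component choose a compact connected domain $T'\subset3B$ which contains $K$ in its interior and meets these balls.

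The zero set of any map $C^1$-close to $g'$ contains a graph $T$ over $T'$. This graph includes all zeros near $K$, and $\tau$ is bounded below on it. Also, for $\tilde g$ close to $g$, the set $Z_\ell(\tilde g)\cap\partial B'$ lies close to $K$. So any smooth $u$ supported in $B'$ and close to $g'-g$ works on a neighbourhood of $g$.

If $\min\tau_g\ge\ell$, we choose $u$ so that in addition all zeros of $g+u$ are regular, using the density of transverse maps. If $\min\tau_g<\ell$, the last assertion is vacuous near $g$. ∎

**Lemma 2.2.3.** *Let $\mathcal B\subset\mathbb R^n$ be a compact set with finitely many components, all of diameter less than $D$. There is an unbounded set $\Omega$, disjoint from $\mathcal B$, which meets every connected set of diameter at least $D$. Any two points of $\Omega$ are joined in $\Omega$ within distance $D$ of the segment between them.*

*Proof.* Thicken the components slightly into disjoint connected smooth domains, and fill in the bounded components of the complement of each. The filled domains have diameter less than $D$ and are disjoint or nested. Their boundaries are connected, by the Jordan–Brouwer theorem. Let $\Omega$ be the complement of the interiors of the maximal ones. A segment is rerouted along their boundaries. ∎

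### 2.3 Probabilistic estimates

Let $\mathcal X$ be the completion of $C_c^\infty(\mathbb R^n,\mathbb R^k)$ for the norm $\|u\|=\sup_xe^{|x|}|u|_2(x)$. Splitting $W$ along the unit cubes gives
$$f=\sum_{z\in\mathbb Z^n}f_z(\cdot-z),$$
where the $f_z$ are independent copies of $\varphi*(1_{Q_0}W)$. Their law $\nu$ is a Gaussian measure on $\mathcal X$.

**Lemma 2.3.1.** *The maps $\varphi*h$, $h\in L^2(Q_0,\mathbb R^k)$, are dense in $\mathcal X$. Hence $\nu$ charges every ball of $\mathcal X$.*

*Proof.* Let $\lambda\in\mathcal X^*$ vanish on these maps. For $w\in\mathbb R^k$, the function $y\mapsto\lambda(\varphi(\cdot-y)w)$ is entire on $\mathbb C^n$ and vanishes on $Q_0$, hence everywhere. For imaginary $y$, this says that the tempered distribution $\varphi\lambda$ has zero Fourier transform. Thus $\lambda$ vanishes on $C_c^\infty$, and $\lambda=0$. ∎

From now on, $B$ is the open ball of radius $\sqrt n$ centred at $0$, and
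$$\kappa_z(g)=\sup_{z+10B}\max\big(|g|_2,\ 1/\tau_g\big).$$

**Lemma 2.3.2.** *For every finite $S\subset\mathbb Z^n$ and all $t_z\ge1$,*
$$\mathbb P\big(\kappa_z(f)\ge t_z\text{ for all }z\in S\big)\le\prod_{z\in S}Ct_z^{-c}.$$

*Proof.* Let $N_0$ be a large integer. Keeping only the class modulo $N_0\mathbb Z^n$ for which $\prod t_z$ is largest, we may assume that $S$ is $N_0$-separated. For any points $y_z\in z+10B$, the covariance matrix of the $1$-jets of $f$ at these points is then diagonally dominant. The joint density of any $j$ of these jets is thus at most $C^j$.

Put $s_z=t_z^{1/(2nk+2n+2)}$. If $\kappa_z(f)\ge t_z$, one of the following holds.

1. $\sup_{z+10B}|f|_2\ge s_z$.
2. At some point of a fixed $t_z^{-1}$-net of $z+10B$, we have $\tau_f\le2s_z/t_z$ and $\|Df\|\le s_z$.

The matrices of rank less than $k$ have codimension $n-k+1$. So the jets in case 2 form a set of volume at most $C(s_z/t_z)^{n+1}s_z^{nk}$. The net has at most $Ct_z^n$ points. Hence case 2 holds throughout a given $S_2\subset S$ with probability at most $\prod_{S_2}Ct_z^{-1/2}$.

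For $S_1\subset S$, the seminorm $(\sum_{S_1}\sup_{z+10B}|f|_2^2)^{1/2}$ has mean at most $C|S_1|^{1/2}$ and is $C$-Lipschitz in $W$. So case 1 holds throughout $S_1$ with probability at most $\prod_{S_1}Ce^{-cs_z^2}$. Take the geometric mean of the two bounds and sum over the partitions $S=S_1\sqcup S_2$. ∎

**Lemma 2.3.3.** *For all $A,c>0$ there is $\epsilon>0$ with the following property. Let $\mathcal N$ be a subset of a complete Riemannian manifold with at most $As^n$ points in each ball of radius $s\ge1$. Let $s_x\ge0$, $x\in\mathcal N$, be random integers such that*
$$\mathbb P(s_x\ge t_x\text{ for all }x\in S)\le\prod_{x\in S}\epsilon e^{-ct_x}$$
*for all finite $S$ and integers $t_x\ge1$. Then a given unit ball meets a component of $\bigcup_{s_x\ge1}B(x,s_x)$ of diameter at least $D$ with probability at most $e^{-cD/8}$.*

*Proof.* There would be a chain of distinct balls starting from the unit ball, each meeting the next, with radii $t_i$ satisfying $\sum t_i\ge D/4$. Given the radii, there are at most $\prod_iA2^nt_i^{2n}$ choices of centres. The probability is therefore at most
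$$e^{-cD/8}\sum_{N\ge1}\Big(\epsilon A2^n\sum_{t\ge1}t^{2n}e^{-ct/2}\Big)^N,$$
and the sum is at most $1$ for small $\epsilon$. ∎

### 2.4 A discrete model

Let $\epsilon,\ell\in(0,1/2)$. Let $\alpha$ be a probability measure on a finite subset of $C_c^\infty(\mathbb R^n,\mathbb R^k)$, whose elements we call *letters*. We say that $\alpha$ is *symmetric* if it is invariant under the isometries of $Q_0$ and under the sign changes $s_1,\dots,s_k$ of the coordinates of $\mathbb R^k$.

**Definition 2.4.1.** For $z\in\mathbb Z^n$, take independent variables: a letter $a_z$ of law $\alpha$, a Bernoulli variable $o_z$ of parameter $\epsilon$, and a uniform variable $U_z\in[0,1]$. Put $F=\sum_za_z(\cdot-z)$. The cube $Q_z$ is *sound* if $o_z=0$ and $\kappa_z(F)\le1/\ell$.

Subdivide the unit cubes into equal closed cubical cells of side at most $1/3$. We take them small enough for $(*)$, with $M=1/\ell$, to apply to points of adjacent cells. Let $\omega_0$ be the union of the cells which lie in a sound cube and contain a zero of $F$. Set
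$$\omega_p=\omega_0\cup\bigcup_{U_z\le p}Q_z .$$
The added cubes are called *wired*.

**Proposition 2.4.2.** *For all $\epsilon,\ell$ there are a symmetric $\alpha$ and $p_*\in(0,1/2)$ with the following properties.*

1. *In some coupling with $f$, every cube with $o_z=0$ and $\kappa_z(f)\le1/(2\ell)$ is sound.*
2. *In some coupling with $f$, there is a map $\Phi:\omega_{p_*}\to Z(f)$ such that, for every path $\gamma$ of $\omega_{p_*}$ from $x$ to $y$, the points $\Phi(x)$ and $\Phi(y)$ are joined in $Z(f)$ within distance $C_0$ of $\gamma$. The constant $C_0$ depends only on $n$.*

*Proof.* **Step 1: surgeries.** This step is deterministic. Let $F$ be a smooth map and $\xi\in\{0,1\}^{\mathbb Z^n}$.

Choose a partition of unity $\psi(\cdot-z)$ with $\psi$ supported in $B$. Put $H_0=F\sum\psi(\cdot-z)$, the sum being over those $z$ with $|F|_2\le1/\ell$ on $z+B$. Then $|H_0|_2\le M_0=C/\ell$ everywhere. Moreover $H_0=F$ on $z+8B$ whenever $\kappa_z(F)\le1/\ell$. Put $\ell_0=\ell/2$.

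Colour $\mathbb Z^n$ periodically with colours $1,\dots,J$, so that the closures of the balls $z+5B$ of any one colour are disjoint. At stage $j$, apply Lemma 2.2.2 to $H_{j-1}$, with parameters $M_{j-1},\ell_{j-1}$, around each $z$ of colour $j$. The choices are made by a fixed rule depending only on the restriction to $z+3B$. This gives $B'_z,u_z,T_z$ and a constant $\ell_j$. Put
$$H_j=H_{j-1}+\sum_{z\text{ of colour }j}\xi_zu_z,\qquad \Gamma_j=Z_{\ell_j}(H_j)\cup\bigcup_{\substack{z\text{ of colour}>j\\ \xi_z=1}}(z+B).$$
Then $|H_j|_2\le M_j$, where $M_j$ and $\ell_j$ do not depend on $F$ or $\xi$.

A path in $\Gamma_{j-1}$ can be turned into a path in $\Gamma_j$. Indeed, let $z$ have colour $j$ and $\xi_z=1$. A point of $\Gamma_{j-1}\cap\partial B'_z$ lies either in $T_z$ or in one of the balls of $\Gamma_j$, and such a ball meets $T_z$. We replace the part of the path between its first and last visits to $\overline{B'_z}$ by a path through $T_z$ and these balls. An endpoint in $\overline{B'_z}$ is moved to a fixed point of $T_z$. After $J$ stages, a path in $\Gamma_0$ has become a path in $Z_{\ell_J}(H_J)$ at bounded distance from it. All its new points lie in balls $z+3B$ with $\xi_z=1$.

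We now express the result as a modification of $F$. Let $\chi$ be smooth, equal to $1$ on $4B$ and supported in $5B$. Put $F_0=F$ and, for $z$ of colour $j$,
$$v_z=u_z+\chi(\cdot-z)(H_{j-1}-F_{j-1}),\qquad F_j=F_{j-1}+\sum_{z\text{ of colour }j}\xi_zv_z .$$
Then $H_J-F_J=(H_0-F)\prod_{\xi_z=1}(1-\chi(\cdot-z))$. So $F_J=H_J$ on $z+4B$ whenever $\xi_z=1$ or $\kappa_z(F)\le1/\ell$.

Let $\omega$ be a union of cubes with $\xi_z=1$, and of cells which contain a zero of $F$ and lie in cubes with $\kappa_z(F)\le1/\ell$. Mark a point in each cell of $\omega$, choosing a zero of $F$ when $\xi_z=0$. By $(*)$, the marked points of adjacent cells are joined by a short path of $\Gamma_0$.

Apply the above procedure to such paths, and then Lemma 2.2.1. We obtain constants $C_0=C_0(n)\ge10\sqrt n$ and $\eta_0\in(0,\ell)$, independent of $F$ and $\xi$, such that a map $\Phi:\omega\to Z(f)$ as in assertion 2 exists provided that
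$$|f-F_J|_2\le\eta_0\quad\text{on the }C_0\text{-neighbourhood of }\omega.\tag{1}$$

**Step 2: sampling $f$.** Choose $\eta>0$ with $\eta\sum_ze^{-|x-z|/2}\le\eta_0$ for all $x$. Let $M$ be large and put $\epsilon_M=\nu(\|u\|>M)$, so that $0<\epsilon_M\le Ce^{-cM^2}$.

Choose a finite symmetric set of letters, of norm at most $2M$, whose $\eta$-balls cover a set of $\nu$-measure at least $1-2\epsilon_M$. Condition $u\sim\nu$ on this set, and pick $a$ uniformly among the letters within $\eta$ of $u$. Let $\mu$ be the law of $(a,u)$. The law $\alpha$ of $a$ is symmetric.

When $F$ is built from these letters, the maps $v_z(z+\cdot)$ range over a finite set $\mathcal V$ of maps supported in $5B$. Let $\beta\ge0$ be small. Independently for each $z$, draw $(a_z,f_z)$ as follows.

* With probability $1-4\epsilon_M$ the site is *plain*, and $(a_z,f_z)\sim\mu$.
* With probability $\beta$ it is *active*. We draw $a_z\sim\alpha$ and an independent uniform $w_z\in\mathcal V$. Then $f_z$ has law $\nu$ conditioned on $\|f_z-a_z-w_z\|\le\eta$.
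* Otherwise it is *residual*. We draw $a_z\sim\alpha$ and, independently, $f_z$ with the law which makes its overall law equal to $\nu$.

By Lemma 2.3.1, the first two cases contribute at most $(1-2\epsilon_M+C_M\beta)\nu$ to the law of $f_z$. So the construction is possible for small $\beta$, and $f=\sum f_z(\cdot-z)$ is a Bargmann–Fock field.

Colour by colour, set $\xi_z=1$ if $z$ is active and $w_z=v_z(z+\cdot)$, and $\xi_z=0$ otherwise. Let $r_*$ be a large integer depending only on $n$, and put
$$r_z=\begin{cases}0&\text{if }z\text{ is plain or }\xi_z=1,\\ r_*&\text{if }z\text{ is active and }\xi_z=0,\\ r_*+\lceil2\log((\|f_z\|+2M)/\eta)\rceil&\text{if }z\text{ is residual.}\end{cases}$$
The map $v_z$ depends only on the letters and on the $\xi$ of earlier colours. Hence the pairs $(\xi_z,r_z)$ are i.i.d. and independent of the letters.

Let $\mathcal S=\bigcup_{r_z>0}\Lambda_{r_z}(z)$. At a point $x$ within $C_0$ of a cube $Q_y$ with $y\notin\mathcal S$, each site $z$ contributes at most $\eta e^{-|x-z|/2}$ to $|f-F_J|_2(x)$. Thus (1) holds if $\omega$ uses only such cubes.

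**Step 3: domination of $\mathcal S$.** Take independent Bernoulli variables $\zeta_{y,z,r}$, for $r\ge1$ and $y\in\Lambda_r(z)\cap\mathbb Z^n$, with parameters $\epsilon2^{-r-1}(2r+1)^{-n}$. The variables $\max_{z,r}\zeta_{y,z,r}$ are i.i.d. with parameter at most $\epsilon/2$. Let $\hat r_z$ be the largest $r$ such that $\zeta_{y,z,r}=1$ for all $y$, or $0$ if there is none. These variables are i.i.d., with $\mathbb P(\hat r_z\ge r)\ge e^{-Cr^{n+1}}$.

On the other hand, Fernique's theorem gives, for $r\ge1$,
$$\mathbb P(r_z\ge r)\le\beta1_{r\le r_*}+Ce^{-c(M^2+e^r)},$$
with constants independent of $M$. Take $M$ large and then $\beta$ small. The conditional law of $r_z$ given $\xi_z$ is then stochastically dominated by that of $\hat r_z$. So for any $\epsilon'\ge\epsilon/2$ there are i.i.d. Bernoulli variables $\hat o_z$ of parameter $\epsilon'$, independent of $(a,\xi)$, and equal to $1$ on $\mathcal S$.

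Finally take $p_*$ small, $\epsilon'=\epsilon(1-p_*)$ and $\beta=|\mathcal V|p_*/(1-\epsilon')$. The disjoint events $\{\hat o_z=0,\xi_z=1\}$ and $\{\hat o_z=1\}$ have the same probabilities as $\{U_z\le p_*\}$ and $\{U_z>p_*,o_z=1\}$. Couple so that they coincide. Then $\omega_{p_*}$ uses only cubes $Q_y$ with $y\notin\mathcal S$, and assertion 2 follows. The same construction with $\beta=0$ has $F_J=F$ and gives assertion 1. ∎

By assertion 1 and Lemma 2.3.2, the cubes indexed by a finite set $S$ are all unsound with probability at most $2^{|S|}\max(\epsilon,C\ell^c)^{|S|/2}$. Using Lemma 2.3.3, we fix $\epsilon$ and $\ell$ so small that
$$\mathbb P(\text{a chain of unsound cubes joins }Q_0\text{ to }\partial\Lambda_r)\le Ce^{-cr}.\tag{2}$$
We then fix $\alpha$ and $p_*$.

### 2.5 Percolation in the discrete model

In this paragraph distances are taken in the sup norm, and $A\leftrightarrow A'$ means that a path joins $A$ to $A'$. Fix an integer $\rho\ge2$ such that $\omega_p\cap Q_z$ and the soundness of $Q_z$ depend only on the variables $(a_y,o_y,1_{U_y\le p})$ with $y\in\Lambda_\rho(z)$. Given a region, the components of $\omega_p$ in it which meet a set $A$ can be explored by revealing only sites within $\rho+1$ of these components or of $A$.

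#### 2.5.1 Long paths

For an integer $w$, let $S_w$ be the slab $\{0\le x_n\le w\}$.

**Lemma 2.5.1.** *Let $N$ be a large integer and $\log^2N\le w\le N/10$. For some $z\in\mathbb Z^n$,*
$$\mathbb P\big(Q_z\leftrightarrow\partial\Lambda_N(z)\text{ in }\omega_0\cap S_w\big)\ge N^{-n}.$$

*Proof.* We twist the model. Keep the variables independent for $z\in[0,3N)^k\times\mathbb Z^{n-k}$, and extend them by
$$a_{z+3Ne_i}=s_ia_z,\qquad o_{z+3Ne_i}=o_z\qquad(1\le i\le k).$$
Since $\alpha$ is symmetric, the law in any box of side less than $3N$ is unchanged. Soundness and $\omega_0$ are periodic. With $\mathbb T=\mathbb R^k/3N\mathbb Z^k$, the map $F$ is now a section, over $\mathbb T\times\mathbb R^{n-k}$, of the sum $\mathcal M$ of $k$ Möbius bundles.

Let $V=\mathbb T\times[0,N]\times\{0\}^{n-k-2}\times[0,w]$. By (2), with probability at least $1/2$ no chain of unsound cubes joins the faces $x_n=0$ and $x_n=w$ in $V$. There is then a continuous function $\phi$ on $V$ equal to $-1$ on the first face, to $1$ on the second, and to $\pm1$ on each unsound cube. The zeros of $(F,\phi)$ meet no unsound cube, so $\omega_0$ is a neighbourhood of them.

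For fixed $x_{k+1}$, the pair $(F,\phi)$ is a section of $\mathcal M\oplus\mathbb R$ over $\mathbb T\times[0,w]$. It is homotopic, through sections without zeros on the boundary, to
$$\big(\sin(\pi x_1/3N),\dots,\sin(\pi x_k/3N),\ 2x_n/w-1\big),$$
which has exactly one zero, a regular one. Hence the zero set of a generic smooth approximation of $(F,\phi)$ is a compact curve with an odd number of endpoints on $x_{k+1}=0$. Its other endpoints lie on $x_{k+1}=N$. One of its arcs joins these two faces, and this arc lies in $\omega_0$ if the approximation is close enough.

The arc starts in one of $(3N)^k(w+1)$ cubes. The event in the statement has the same probability in the twisted and untwisted models. Since $k+1<n$, the lemma follows. ∎

We use the following inequality of [OSSS]. Let an event $A$ depend on finitely many independent variables with finite ranges. Suppose it is determined by a randomized algorithm which reveals each variable with probability at most $\delta_0$. Then
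$$\mathbb P(A)(1-\mathbb P(A))\le\delta_0\sum_z\mathrm{Inf}_z,$$
where $\mathrm{Inf}_z$ is the probability that resampling the variable $z$ changes $1_A$.

**Lemma 2.5.2.** *Let $p\in(0,p_*]$ and $\delta\in(0,1/10)$. For large integers $R$,*
$$\mathbb P\big(\Lambda_{R^{3\delta}}\leftrightarrow\partial\Lambda_{6R}\text{ in }\omega_p\big)\ge1-e^{-cR^\delta}.$$

*Proof.* Let $w=\lceil R^\delta\rceil$ and $\theta=\max_z\mathbb P(Q_z\leftrightarrow\partial\Lambda_{7R}(z)\text{ in }\omega_p\cap S_w)$. The box $\Lambda_{R^{3\delta}}$ is crossed by $cR^{2\delta}$ independent translates of $S_w$. So it suffices to show that $\theta>R^{-\delta}$. Suppose that this fails.

Take $z_0$ from Lemma 2.5.1 with $N=R^2$. For $q\in[p/2,p]$, let $P(q)$ be the probability of the event $A$ that $Q_{z_0}\leftrightarrow\partial\Lambda_N(z_0)$ in $\omega_q\cap S_w$. Then $R^{-2n}\le P(q)\le\theta\le1/2$.

To determine $A$, pick $j$ uniformly in $\{1,\dots,N\}$ and explore the components of $\omega_q\cap S_w\cap\Lambda_N(z_0)$ which meet $\partial\Lambda_j(z_0)$. A given site is revealed with probability at most $C(R^{-1}+\theta)\le CR^{-\delta}$.

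If $A$ fails but holds after resampling at $z$, then it also holds after wiring all the cubes centred in $\Lambda_\rho(z)$. Wiring them one at a time shows that
$$\mathrm{Inf}_z\le C\sum_{y\in\Lambda_\rho(z)}\mathbb P(\text{the wiring of }Q_y\text{ is pivotal for }A).$$
By Russo's formula, $\sum_z\mathrm{Inf}_z\le CP'(q)$. Thus $P'(q)\ge cR^\delta P(q)$, which gives $P(p/2)\le e^{-cR^\delta}$. This contradicts $P(p/2)\ge R^{-2n}$. ∎

#### 2.5.2 Gluing

**Lemma 2.5.3.** *Let $p<p'$ and let $\Lambda$ be a box. Suppose that an exploration of the variables defining $\omega_p$ produces:*

* *closed sets $A,A'\subset\Lambda$;*
* *boxes $V_1,\dots,V_N\subset\Lambda$ at mutual distance more than $10\rho$;*
* *unit cubes $Q^i,Q'^i\subset V_i$ meeting $A$ and $A'$ respectively.*

*Assume that every revealed site within $\rho+1$ of $\bigcup V_i$ is within $\rho+1$ of $A\cup A'$. Assume also that, in an independent copy of $\omega_p$, each event $\{Q^i\leftrightarrow Q'^i\text{ in }V_i\}$ has probability at least $t$. Then, given the exploration, $A\leftrightarrow A'$ in $\omega_{p'}\cap\Lambda$ with probability at least $1-(1-t(p'-p)^C)^N$.*

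*Proof.* Resample the revealed variables. This gives a copy $\omega'$ of $\omega_p$ independent of the exploration. In each $V_i$ it agrees with $\omega_p$ at distance more than $3\rho$ from $A\cup A'$.

The events $\{Q^i\leftrightarrow Q'^i\text{ in }\omega'\cap V_i\}$ are independent. When one of them holds, stop the path when it first comes within $3\rho$ of $A'$, and keep the part after it was last within $3\rho$ of $A$. This part is either a single point or a path of $\omega_p$. It suffices that the cubes centred within $4\rho$ of its endpoints be wired in $\omega_{p'}$. Given everything at level $p$, this has probability at least $(p'-p)^C$, independently for different $i$. ∎

**Lemma 2.5.4.** *For $p>0$ there is $C_1$ such that, for $s\ge2$ and $x,y\in\mathbb Z^n$ at distance at most $s$,*
$$\mathbb P\big(Q_x\leftrightarrow Q_y\text{ in }\omega_p\cap\Lambda_{2s}(x)\big)\ge s^{-C_1}.$$

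*Proof.* First let $x=0$ and $y=te_1$. For bounded $t$, wire the row of cubes between them. Otherwise put $N=\lfloor t/2\rfloor-2\rho$. By Lemma 2.5.1 and symmetry, some $z\in\Lambda_N$ with $z_1=N$ satisfies
$$\mathbb P(Q_0\leftrightarrow Q_z\text{ in }\omega_0\cap\Lambda_N)\ge cN^{-2n}.$$
The mirror image of this event in the hyperplane $x_1=t/2$ is independent of it. It remains to wire a bounded row of cubes from $z$ to its mirror image.

In general, go from $x$ to $y$ in $n$ steps parallel to the axes. Start at level $p/n$ and apply Lemma 2.5.3, with one box and increment $p/n$, at each corner. There $A$ is the union of $Q_x$ and the components meeting it, and $A'$ is the next target cube. ∎

**Proposition 2.5.5.** *Let $p=p_*/2$. With probability tending to one as $R\to\infty$, all the paths of $\omega_p\cap\Lambda_{3R}$ from $\Lambda_R$ to $\partial\Lambda_{3R}$ lie in one component of $\omega_{p_*}\cap\Lambda_{3R}$.*

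*Proof.* Let $s=R^{3\delta}$, with $\delta<1/10$ so small that $s^{C_1+1}\le\sqrt R$. Call *arms* the components of $\omega_p\cap\Lambda_{3R}$ which meet $\partial\Lambda_{3R}$. By Lemma 2.5.2, with probability tending to one,
$$\text{every point of }\Lambda_{2R}\text{ is within }s+1\text{ of an arm.}\tag{3}$$

Put $J=\lceil\log^2R\rceil$, $p_j=p+jp/J$ and $R_j=2R-jR/J$. Let $\mathcal K_j$ be the set of components of $\omega_{p_j}\cap\Lambda_{3R}$ which contain an arm meeting $\Lambda_{R_j}$. Since our sets are unions of cells, $|\mathcal K_j|\le CR^n$.

Fix $j<J$. Explore the arms, revealing the variables at level $p$ only, and then the elements of $\mathcal K_j$ at level $p_j$. This determines whether (3) holds; assume that it does, and that $|\mathcal K_j|\ge2$. Let $A\in\mathcal K_j$ contain an arm meeting $\Lambda_{R_{j+1}}$, and suppose that another element of $\mathcal K_j$ does too. Let $A'$ be the union of all the elements of $\mathcal K_j$ other than $A$.

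For $R_{j+1}\le t\le R_j-10s$, the connected set $\partial\Lambda_t$ meets both $A$ and $A'$. By (3) it is covered by their closed $(s+1)$-neighbourhoods. So it contains a point within $s+1$ of both.

Taking values of $t$ spaced by $20s$, we get $cR/(Js)$ well separated boxes of radius $6s$. Each is centred at a cube meeting $A$ and contains, within $3s$ of its centre, a cube meeting $A'$. These boxes are at distance at least $s$ from $\partial\Lambda_{R_j}$, so the sites revealed near them are within $\rho+1$ of $A\cup A'$. The proof of Lemma 2.5.3 applies to this two-stage exploration, since the unrevealed sites remain independent with their original law. With Lemma 2.5.4, it shows that $A$ fails to be joined to $A'$ at level $p_{j+1}$ with probability at most $\exp(-c\sqrt R\,J^{-C})$.

Take a union bound over $A$ and $j$. With probability tending to one, for every $j$, either $|\mathcal K_{j+1}|\le1$ or each element of $\mathcal K_{j+1}$ contains at least two elements of $\mathcal K_j$. Hence $|\mathcal K_J|\le1$. ∎

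**Corollary 2.5.6.** *For every $\epsilon_1>0$ there are an integer $R_0$ and a random set $\mathcal G\subset R_0\mathbb Z^n$, coupled with $f$, such that:*

1. *$\mathbb P(S\cap\mathcal G=\emptyset)\le\epsilon_1^{|S|}$ for every finite $S\subset R_0\mathbb Z^n$;*
2. *there are points $b_x\in Z(f)\cap\Lambda_{R_0}(x)$, $x\in\mathcal G$, such that $b_x$ and $b_{x'}$ are joined in $Z(f)\cap\Lambda_{7R_0}(x)$ whenever $x,x'\in\mathcal G$ are at distance $R_0$.*

*Proof.* Put $R=2R_0$. Let $x\in\mathcal G$ if the events of Lemma 2.5.2 and Proposition 2.5.5, with $p=p_*/2$, hold after translation to $x$. These events have probability tending to one and depend only on $\Lambda_{13R_0}(x)$. This gives assertion 1 for large $R_0$. Let $b_x$ be the image under $\Phi$ of the starting point of the path given by Lemma 2.5.2. The paths at $x$ and $x'$ both go from $\Lambda_R(x)$ to $\partial\Lambda_{3R}(x)$, which gives assertion 2. ∎

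### 2.6 Proof of Theorem 2.1.1

Distances are Euclidean again. The paths in assertion (b) may pass through places where $f$ is barely transverse, so they need not be visible in the discrete model.

#### 2.6.1 The skeleton

For $x\in R_0\mathbb Z^n$, let $\kappa^x$ be the maximum of $\kappa_z(f)$ over $z\in x+[-R_0/2,R_0/2)^n$. Given $K\ge1$, put
$$s_x=\begin{cases}0&\text{if }x\in\mathcal G\text{ and }\kappa^x\le K,\\ 2n+\lceil\log^+(\kappa^x/K)\rceil&\text{otherwise.}\end{cases}$$
Choose $\epsilon_1$ small in Corollary 2.5.6, and then $K$ large. By Lemma 2.3.2 and the Cauchy–Schwarz inequality, Lemma 2.3.3 applies in units of $R_0$. So with probability tending to one, the components of $\bigcup_{s_x\ge1}B(x,s_xR_0)$ which meet $B(0,4R)$ have diameter less than $D=\log^2R$. Let $\mathcal B$ be their union, and let $\Omega$ be given by Lemma 2.2.3.

Put $r_0=10\sqrt n\,R_0$. For $y\in B(0,4R)\setminus\mathcal B$, let $b(y)=b_x$, where $x$ is a point of $R_0\mathbb Z^n$ nearest to $y$. The definitions give two properties.

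* **(P1)** For such $y$ and all $x\in\mathbb R^n$, we have $\max(|f|_2,1/\tau_f)(x)\le Ke^{|x-y|}$.
* **(P2)** If a path joins $y$ to $y'$ in $B(0,4R)\setminus\mathcal B$, then $b(y)$ and $b(y')$ are joined in $Z(f)$ within distance $r_0$ of this path.

Hence the points $b(y)$, $y\in\Omega\cap B(0,2R)$, are all joined in $Z(f)\cap B(0,3R)$. This proves (a).

Every path as in (b) meets $\Omega$. So if (b) fails, there are such a path $\gamma$ and a point $a\in\gamma\cap\Omega$ with
$$a\text{ not joined to }b=b(a)\text{ in }Z(f)\cap B(0,3R).\tag{4}$$
Let $\mathcal F$ be the set of maps $f$ for which data $\mathcal B,\Omega,b(\cdot),\gamma,a$ with all these properties exist. We must show that $\mathbb P(f\in\mathcal F)\to0$.

#### 2.6.2 Surgeries along a path

Apply Lemma 2.2.2 to the ball of radius $r_0$, with parameters $Ke^{4r_0}$ and $K^{-1}e^{-4r_0}$. This gives a finite set $\mathcal U$. For each $u\in\mathcal U$, Lemma 2.3.1 provides $h_u=\varphi*\tilde h_u$ with $\|h_u-u\|\le\eta$, where $\eta$ is a small constant.

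Let $j=2n+1$. For $f\in\mathcal F$, choose $y_1,\dots,y_j\in\gamma\cap\Omega$ such that $a,y_1,\dots,y_j$ are at mutual distance at least $3D^2$. Let $z_i\in\mathbb Z^n$ be nearest to $y_i$. By (P1), Lemma 2.2.2 applies to $f$ around $z_i$. It gives $u_i\in\mathcal U$, a ball $B_i'$ containing $y_i$ and $b(y_i)$, and a path-connected set $T_i\supset Z(f)\cap\partial B_i'$.

We call $\Pi=\{(z_i,u_i)\}_{1\le i\le j}$ a *plan* for $f$. Every subpath of $\gamma$ of diameter $D$ meets $\Omega$, so
$$\text{each }f\in\mathcal F\text{ has at least }c(\sqrt R/D^2)^j\text{ plans.}\tag{5}$$

For $I\subset\{1,\dots,j\}$, put
$$g_I=f+\sum_{i\in I}u_i(\cdot-z_i),\qquad f_I=f+\sum_{i\in I}h_{u_i}(\cdot-z_i).$$
By (P1) and the last assertion of Lemma 2.2.2, we have $\tau_{g_I}(x)\ge ce^{-|x-z_i|}$ for all $x$ and $i$. So Lemma 2.2.1 gives a diffeomorphism $\phi_I:Z(g_I)\to Z(f_I)$.

By $(*)$ and (P1), fix $\epsilon_2\in(0,1)$ such that the zeros of $f$ within $4\epsilon_2$ of $a$, or of $b$, are joined to that point within distance $1$. Take $\eta$ so small that $\phi_I$ moves points by at most $\epsilon_2$. Write $h_\Pi=\sum_{i\le j}h_{u_i}(\cdot-z_i)$.

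**Lemma 2.6.1.** *A given map can be written as $f+h_\Pi$, with $f\in\mathcal F$ and $\Pi$ a plan for $f$, in at most $CR^nD^{2nj}$ ways.*

*Proof.* Fix points $\bar a,\bar b$ of a fixed $\epsilon_2$-net which are within $\epsilon_2$ of $a,b$. Since $|a-b|\le r_0$, there are at most $CR^n$ choices.

Call a point $y\in Z(f_I)\cap B(0,2R)$ *anchored* if the following holds. For every family of at most $j$ balls of radius $4r_0$, centred at distance at least $D^2$ from $y$ and $\bar b$, some path of $Z(f_I)\cap B(0,2R)$ joins $y$ to $B(\bar b,2\epsilon_2)$ and avoids these balls. This notion depends only on $f_I$ and $\bar b$.

*(i) For $i\in I$, every point of $\phi_I(T_i)$ is anchored.*

Enlarge the given balls to radius $12r_0$ and add them to $\mathcal B$. The components of the union have diameter less than $CD$, and Lemma 2.2.3 gives a new set $\Omega'$. From $y_i$ and from $a$ we reach $\Omega'$ by paths of $\Omega$ of diameter $CD$. These stay away from the added balls. So $y_i$ is joined to $a$ in $B(0,3R/2)$ by a path avoiding $\mathcal B$ and the enlarged balls.

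By (P2) we get a path of $Z(f)$ from $b(y_i)\in B_i'$ to $b$. Reroute it through $T_{i'}$ at each ball $B'_{i'}$, $i'\in I$, which it meets. We obtain a path of $Z(g_I)$ from any prescribed point of $T_i$ to $b$. Its image under $\phi_I$ avoids the given balls.

*(ii) If a path of $Z(f_I)\cap B(0,2R)$ goes from $B(\bar a,2\epsilon_2)$ to an anchored point $y$ without meeting any $\phi_I(T_i)$, $i\in I$, then $|y-z_i|<D^2$ for some $i\in I$.*

Otherwise we could extend the path to $B(\bar b,2\epsilon_2)$ while avoiding the balls $B(z_i,4r_0)\supset\phi_I(T_i)$. Its preimage under $\phi_I$ would avoid the sets $T_i$, so it could not enter the balls $B_i'$, $i\in I$. It would therefore lie in $Z(f)$, which contradicts (4).

Now let $I\ne\emptyset$. There is a path of $Z(f_I)\cap B(0,2R)$ from $B(\bar a,2\epsilon_2)$ to an anchored point: follow $\gamma$ from $a$ until it first meets some $\partial B_i'$ with $i\in I$, and apply $\phi_I$. Choose any such path, as a function of $(f_I,\bar a,\bar b)$ only, and take the infimum of the times at which it is anchored. By (i) and (ii), the corresponding point is within $D^2$ of some $z_i$ with $i\in I$.

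So $(f_I,\bar a,\bar b)$ determines a list of at most $CD^{2n}$ pairs $(z,u)$, one of which is $(z_i,u_i)$ for some $i\in I$. Subtracting the corresponding shift gives $f_{I\setminus\{i\}}$. Repeating this $j$ times recovers $f$ and $\Pi$. ∎

#### 2.6.3 End of the proof

Let $\mathcal F_\Pi$ be the set of maps for which $\Pi$ is a plan. Like $\mathcal F$, it is a projection of a Borel set, hence measurable for the completed law. Let $\mathcal W$ be the event that
$$|\langle W,\tilde h_u(\cdot-z)\rangle|\le(\log R)^{2/3}\quad\text{for all }u\in\mathcal U,\ z\in\mathbb Z^n\cap B(0,2R).$$
Its probability tends to one. The Cameron–Martin formula gives
$$\mathbb P(f\in\mathcal F_\Pi,\ \mathcal W)\le R^{o(1)}\,\mathbb P(f\in\mathcal F_\Pi+h_\Pi).$$
Summing over $\Pi$, and using (5) and Lemma 2.6.1, we get
$$c(\sqrt R/D^2)^{2n+1}\,\mathbb P(f\in\mathcal F,\ \mathcal W)\le R^{n+o(1)}.$$
Hence $\mathbb P(f\in\mathcal F)\to0$. ∎

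## 3 Local uniqueness and the giant component

### 3.1 Statement of the results

We treat two settings at once. In the first, $Y=\mathbb R^n$ and $Z=Z(f)$. In the second, $Y$ is a component of $\mathbb RX$ with the rescaled metric $d\,g_{h_L}$, and $Z=\mathbb RC_\sigma\cap Y$.

Let $\mathcal E(x,r)$ be the event that both of the following hold:

* $Z$ contains a path from $B(x,r)$ to $\partial B(x,10r)$;
* any two paths of diameter at least $r$ in $Z\cap B(x,10r)$ are joined in $Z\cap B(x,11r)$.

**Theorem 3.1.1.** *There are $c,C>0$ such that $\mathbb P(\mathcal E(x,r))\ge1-Ce^{-cr}$ for all $x\in Y$ and $r\ge1$. In the second setting we require that $d$ be large and $r\le c\sqrt d$.*

### 3.2 The Bergman kernel

Equip $X$ with the metric $d\,g_{h_L}$ and multiply its volume measure by $d^n$. We use two known facts.

* **(B1)** The Bergman kernel of $E\otimes L^d$ and its covariant derivatives of any fixed order are bounded by $Ce^{-c\,\mathrm{dist}(x,y)}$, uniformly in $d$. See [MM].
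* **(B2)** Read $\sigma$ near $x\in\mathbb RX$ in normal coordinates and in a real orthonormal frame which is parallel along rays. After multiplication by a factor bounded above and below, its covariance converges in $C^\infty_{\rm loc}$ to that of $f$, uniformly in $x$. See [DLM], and [Le, §3] for the real structure.

A change of volume measure is absorbed in $h_E$. By (B2), $\sigma$ converges in law to $f$ in $C^1$ on every fixed ball. Sections are read in these normalized charts from now on.

Up to a constant factor, $\sigma=P_dW$. Here $P_d$ is the Bergman projection and $W$ is the white noise on the space of real $L^2$ sections over $X$. For $x\in Y$, let $V_x$ be the ball of radius $5R$ in $X$, and put
$$\sigma^x=P_d(1_{V_x}W),\qquad N_x=\sup_{B(x,4R)}|\sigma-\sigma^x|_1 .$$
The sections $\sigma^x$ are independent for points at mutual distance more than $10R$.

By (B1) and Sobolev's inequality, $\mathbb EN_x^2\le Ce^{-cR}$. If $W$ is replaced by a section $h\in L^2$, then (B1) and the Cauchy–Schwarz inequality give
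$$N_x(h)^2\le Ce^{-cR}\int_Xe^{-c\,\mathrm{dist}(x,y)}|h(y)|^2dy .$$
Thus $\sum_{x\in S}N_x(h)^2\le Ce^{-cR}\|h\|_{L^2}^2$ for every $1$-separated set $S$. Gaussian concentration then shows that, for fixed $A$ and large $R$,
$$\mathbb P(N_x\ge R^{-A}\text{ for all }x\in S)\le e^{-R|S|}.\tag{6}$$
The same holds in the first setting, with convolution by $\varphi$ in place of $P_d$.

### 3.3 Proof of Theorem 3.1.1

By Lemma 2.3.2, there is $A$ such that $\tau_f\ge R^{-A}$ on $B(0,4R)$ with probability tending to one. Consider the smooth maps which satisfy this bound and assertions (a), (b) of Theorem 2.1.1. Let $\mathcal O\subset C^1(B(0,4R))$ be their open $R^{-A-1}$-neighbourhood.

Let $\mathcal N$ be a maximal $R/100$-separated subset of $Y$. Call $y\in\mathcal N$ *good* if $\sigma^y\in\mathcal O$ and $N_y<R^{-A-1}$. At a good point, Lemma 2.2.1, applied in both directions, gives two properties.

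* $Z\cap B(y,R/4)$ contains a path $\gamma_y$ of diameter at least $R/5$.
* Any two paths of diameter at least $R/10$ in $Z\cap B(y,R/2)$ are joined in $Z\cap B(y,4R)$.

Take $R$ large and then $d$ large. By Theorem 2.1.1, (B2) and (6), the probability that $\sigma^y\notin\mathcal O$ is as small as we wish. Using independence and (6), we can therefore arrange that a finite set $S\subset\mathcal N$ contains no good point with probability at most $\epsilon^{|S|}$, for any prescribed $\epsilon$. Fix $R$ so that Lemma 2.3.3 applies, in units of $R/100$, to the balls $B(y,R/100)$ with $y$ not good.

We may assume $r\ge100R$. With probability at least $1-Ce^{-cr}$, all the components of the union of these balls which meet $B(x,11r)$ have diameter less than $r/10$. Apply Lemma 2.2.3 to them, with $D=r/5$, in the normal chart at $x$. This chart is almost isometric because $r\le c\sqrt d$. We obtain a set $\Omega$ such that every point of $\mathcal N$ within $R/100$ of $\Omega\cap B(x,11r)$ is good.

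If $y,y'$ are good and at distance at most $R/20$, then $\gamma_y$ and $\gamma_{y'}$ are joined in $Z\cap B(y,4R)$. Following paths of $\Omega$, we see that all the $\gamma_y$ with $y$ within $R/100$ of $\Omega\cap B(x,21r/2)$ lie in one component $\mathcal C$ of $Z\cap B(x,11r)$.

The set $\Omega$ meets both $B(x,r/2)$ and $\partial B(x,21r/2)$, so $\mathcal C$ joins $B(x,r)$ to $\partial B(x,10r)$. Finally, a path of diameter at least $r$ in $Z\cap B(x,10r)$ meets $\Omega$. It thus has a subpath of diameter $R/10$ in $B(y,R/2)$ for one of these good points $y$, and so it lies in $\mathcal C$. ∎

### 3.4 Proofs of Theorem 1.1.1, Corollary 1.1.2 and Theorem 1.3.1

*Proof of Theorem 1.1.1.* We work in the rescaled metric. For $r\ge C\log d$, the events $\mathcal E(x,r)$ hold at all points of a maximal $r$-separated subset of $Y$ with probability at least $1-e^{-cr}$.

The long paths attached to two such points at distance at most $3r$ are joined to each other. Since $Y$ is connected, they all lie in one component $G_\sigma$, and assertion 1 follows. A component of diameter at least $r$ contains a path of diameter exactly $r$. This path lies in one of the balls $B(x,10r)$, hence in $G_\sigma$. This gives assertion 2.

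For assertion 3, start from each of the two points a path of $G_\sigma$ of diameter $r$. Both paths lie in one ball $B(x,10r)$, so they are joined in $B(x,11r)$. ∎

*Proof of Corollary 1.1.2.* We may take $c$ so small that sets of diameter $100r$ lie in convex balls. Subdivide a loop of $Y$ into arcs of diameter at most $r$. Move its vertices to $G_\sigma$ by assertion 1, and join consecutive ones by assertion 3. The new loop is homotopic to the old one, which proves surjectivity.

If a loop of $G_\sigma$ bounds a disc in $Y$, triangulate the disc finely. Treat its interior vertices and edges in the same way. The loop becomes a product of conjugates of boundaries of triangles, each of diameter at most $66r$. ∎

*Proof of Theorem 1.3.1.* The event $\bigcap_{i\ge0}\mathcal E(0,2^ir)$ has probability at least $1-Ce^{-cr}$. On it, the long paths at successive scales are joined, so they lie in one unbounded component. Every component of diameter at least $2r$ which meets $B(0,r)$ coincides with this one. Both assertions follow. ∎

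On $\mathbb RX$, the same argument with the scales $2^ir\le2\log^2d$ gives, for fixed $r$ and uniformly in $x$,
$$\limsup_{d\to\infty}\mathbb P\big(\text{a component other than }G_\sigma\text{ joins }B(x,r)\text{ to }\partial B(x,3r)\big)\le Ce^{-cr}.\tag{7}$$

### 3.5 Proof of Theorem 1.2.1

#### 3.5.1 The volume

Let $v_x$ be the volume of $Z\cap B(x,1)$. Let $v_x^r$ be the volume of the part which is joined to $\partial B(x,3r)$, and $v_x^\infty$ that of the part which lies in $G_\sigma$. Denote by $v,v^r,v^\infty$ the corresponding variables for $f$ at the origin, the last one referring to the unbounded component.

Almost surely $Z(f)$ is regular and transverse to the two spheres involved. So $v_x$ and $v_x^r$ converge in law to $v$ and $v^r$, by (B2). The Kac–Rice formula and (B2) give $\mathbb Ev_x\to\mathbb Ev$, so these non-negative variables are uniformly integrable. By (B1), their values at two distinct fixed points of $Y$ are asymptotically independent.

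It follows that the averages over $x\in Y$ of $v_x$ and $v_x^r$ converge in $L^1$ to $\mathbb Ev$ and $\mathbb Ev^r$. By (7) and uniform integrability, the average of $v_x^\infty$ converges in $L^1$ to $\mathbb Ev^\infty$. Fubini's theorem now gives assertion 1, with $\theta_{n,k}=\mathbb Ev^\infty/\mathbb Ev$.

This constant is positive by Theorem 1.3.1. By Lemma 2.3.1, $Z(f)$ has a closed component inside the unit ball with positive probability, so $\theta_{n,k}<1$.

#### 3.5.2 Connected summands

Almost surely $Z(f)$ has an unbounded component $G$. By Lemma 2.3.2, almost surely $\inf_xe^{|x|}\tau_f(x)>0$ as well. Fix such a map $f$.

Take a small ball disjoint from $Z(f)$ and very close to $G$. Since $\Sigma$ has trivial normal bundle, we can modify $f$ in this ball so that a small copy of $\Sigma$ consists of regular zeros. Join this copy to $G$ by an arc which meets them only along its two end segments. Modify the map along the arc as in the proof of Lemma 2.2.2, so that only one disc of $\Sigma$ and one disc of $G$ are affected. Removing these discs disconnects neither manifold, because $n-k\ge2$.

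After a further small perturbation, we obtain $u\in C_c^\infty$ such that all zeros of $f+u$ are regular and an unbounded component of $Z(f+u)$ contains a copy of $\Sigma$ minus a disc. By Lemma 2.2.1, the same holds for $f+h$ whenever $h$ is close to $u$ in $\mathcal X$.

By Lemma 2.3.1, $h$ can be taken in a fixed countable subset of the Cameron–Martin space. So for one fixed $h$, the field $f+h$ has this property with positive probability. Its law is equivalent to that of $f$. Hence there are $r_1,c_1>0$, depending only on $\Sigma$, such that with probability at least $c_1$ the unbounded component of $Z(f)$ contains such a copy in the open ball of radius $r_1$.

Fix a large $r\ge r_1$. Consider the property of having such a copy, made of regular zeros and joined through regular zeros to a point at distance more than $3r$. It is open in $C^1(B(0,4r))$. By (B2) and (7), for large $d$ each ball $B(x,r_1)$ of $Y$ contains a copy lying in $G_\sigma$ with probability at least $c_1/2$.

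For large $d$, the rescaled manifold contains at least $\sqrt d^{\,n}\,\mathrm{Vol}(Y)/\mathrm{Vol}(B(0,3r_1))$ disjoint balls of radius $r_1$, where $\mathrm{Vol}(Y)$ is the unscaled volume. Assertion 2 follows, with $c'_\Sigma=c_1/(2\,\mathrm{Vol}(B(0,3r_1)))$. ∎
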